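# Tight bounds for the scale-sensitive Sauer–Shelah lemma

Claude

*Autonomous unpublished manuscript*

## Abstract

A family of functions from $[n]$ to $\{0,\dots,b\}$ is *2-separated* if any two members differ by at least 2 at some point. Alon, Ben-David, Cesa-Bianchi, and Haussler [JACM 1997] bounded the size of such a family in terms of its fat-shattering dimension $d$ at the same scale. For fixed $b$ and $d$ their bound is $n^{O(\log n)}$, whereas the Sauer–Shelah lemma gives a polynomial. Later improvements measure the dimension at a smaller scale, and the known superpolynomial examples concern coverings rather than separated families.

We determine the correct bound. For all $1\le d\le n$ and $b\ge 2$, the largest such family has size
$$2^{\Theta\left(d\log b+d\log^2(2n/d)\right)}.$$
So the squared logarithm of $n$ is necessary, already for $b=2$ and $d=1$, and the squared logarithm of $b$ is not.

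The main step is an elementary construction of $n^{\Omega(\log n)}$ pairwise conflicting partial concepts on $n$ points with VC dimension one. We also obtain the tight form of Haussler's packing lemma for partial concepts, and a dichotomy between polynomial and quasi-polynomial growth for every conflict relation on a finite set of labels.

## 1 Introduction

Many arguments in combinatorics and learning theory bound the size of a family of functions by showing that it shatters no large set. The model is the lemma of Sauer, Shelah, and Vapnik and Chervonenkis [15, 16, 17]: a family in $\{0,1\}^n$ of VC dimension $d$ has at most $\sum_{i\le d}\binom ni$ members. This bound is attained, and for fixed $d$ it is polynomial in $n$.

For real-valued functions, both size and dimension are measured at a scale. A family $F\subseteq\mathbb R^n$ is *$\varepsilon$-separated* if $\|f-g\|_\infty\ge\varepsilon$ for all distinct $f,g\in F$. It *$\gamma$-shatters* a set $S\subseteq[n]$ if there is $r\colon S\to\mathbb R$ such that, for every $T\subseteq S$, some $f\in F$ satisfies
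$$f(x)\ge r(x)+\gamma\ \text{ for }x\in T,\qquad f(x)\le r(x)\ \text{ for }x\in S\setminus T.$$
The *fat-shattering dimension* $\mathrm{fat}_\gamma(F)$ is the largest size of a $\gamma$-shattered set. The characterization of uniform convergence by this dimension rests on the following result.

**Theorem 1 (Alon, Ben-David, Cesa-Bianchi, Haussler [2]).** *Let $1\le d\le n$ and $b\ge2$. If $F\subseteq\{0,\dots,b\}^n$ is 2-separated and $\mathrm{fat}_2(F)\le d$, then $\log|F|=O(d\log(2nb/d)\log(nb))$.*

For fixed $b$ and $d$ the bound is $O(\log^2 n)$, and the question whether the exponent 2 is needed goes back to [2]. Rudelson and Vershynin [14] lowered it to $1+\varepsilon$, at the price of measuring the dimension at a scale smaller by a factor of order $\varepsilon$. For Theorem 1 itself, where the two scales agree, we know of no earlier improvement of the exponent and no superpolynomial example.

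**Partial concepts.** The first nontrivial case is $b=2$. Here the middle value plays no part in separation or in shattering, so we may regard it as undefined.

A *partial concept* on a finite set $X$ is a function $c\colon X\to\{0,1,\star\}$. A class of partial concepts *shatters* $S\subseteq X$ if every function $S\to\{0,1\}$ is the restriction of one of its members. Its *VC dimension* is the largest size of a shattered set. Two concepts *conflict* at a point if one takes the value 0 there and the other takes the value 1. A class is *separated* if any two of its members conflict somewhere.

Alon, Hanneke, Holzman, and Moran [3] studied *disambiguations* of such classes. These are sets of functions $X\to\{0,1\}$ that contain an extension of every concept in the class. They proved that a class of VC dimension $d$ on $n$ points has a disambiguation of size $n^{O(d\log n)}$, and that size $n^{(\log n)^{1-o(1)}}$ can be necessary for $d=1$. Their lower bound uses the work of Göös [7] and Balodis et al. [5] on the Alon–Saks–Seymour problem. As we explain in Section 1.2, it gives no large separated class.

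### 1.1 Our results

We find the optimal form of Theorem 1, up to an absolute constant factor in $\log|F|$. We first treat partial concepts, and then reduce the general case to them.

**Partial concepts.** Our first theorem settles the three-valued case.

**Theorem 2.** *Let $1\le d\le n$.*

*(a) Every separated class of VC dimension at most $d$ on at most $n$ points has at most $2^{d\log^2(en/d)}$ members.*

*(b) There is a separated class of VC dimension at most $d$ on $n$ points with at least $2^{d\log^2(2n/d)/1296}$ members.*

Part (a) follows from the argument of [3]. Part (b) is the main contribution, and we outline the idea for $d=1$.

A concept is a sequence of $k$ blocks of $k$ bits, so there are $2^{k^2}$ concepts. A point tests whether a given block equals $a$ or $a'$. Tests of different blocks are independent, so they would form large shattered sets. To prevent this, a test returns 0 only if all other blocks have prescribed fingerprints. Two tests cannot be shattered if the fingerprint prescribed by one distinguishes the two alternatives of the other.

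We can afford only $O(k)$ bits of fingerprints per point, and short fingerprints have collisions. We therefore let their lengths depend on the test. If $a$ and $a'$ agree on exactly the first $\ell$ bits of the fingerprint used by block $j$, then the test prescribes $\ell+1$ bits about block $j$. Of any two tests, the one with the longer collision now distinguishes the alternatives of the other. For random fingerprints, the collision lengths of each pair $a\ne a'$ sum to $O(k)$. Hence there are only $2^{O(k)}$ points.

**General ranges.** Theorem 2(a), applied to all thresholds, gives the bound $O(d\log^2(nb/d))$. We show that the range contributes only a single logarithm.

**Theorem 3.** *Let $1\le d\le n$ and $b\ge2$, and put $E=d\log b+d\log^2(2n/d)$.*

*(a) Every 2-separated $F\subseteq\{0,\dots,b\}^n$ with $\mathrm{fat}_2(F)\le d$ satisfies $\log|F|=O(E)$.*

*(b) Some such family satisfies $\log|F|=\Omega(E)$.*

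*The implied constants are absolute.*

The answer is the same for real-valued functions, at every fixed ratio of scales strictly between 1 and 2.

**Theorem 4.** *Fix $\lambda\in(1,2)$. Let $1\le d\le n$ and $0<\gamma\le1/2$, and put $E=d\log(1/\gamma)+d\log^2(2n/d)$.*

*(a) Every $\lambda\gamma$-separated $F\subseteq[0,1]^n$ with $\mathrm{fat}_\gamma(F)\le d$ satisfies $\log|F|=O_\lambda(E)$.*

*(b) Some such family satisfies $\log|F|=\Omega(E)$.*

**General conflict relations.** Let $H$ be a finite simple graph. We think of its vertices as labels and of its edges as conflicting pairs. A family $F\subseteq V(H)^n$ is *$H$-separated* if any two members take adjacent values at some coordinate. Its *$H$-dimension* is the largest size of a set $S\subseteq[n]$ for which there are edges $e_x$, $x\in S$, such that every element of $\prod_{x\in S}e_x$ is the restriction of a member of $F$.

The graph $K_2$ gives the setting of the Sauer–Shelah lemma, and complements of paths give that of Theorem 1. We classify all graphs.

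**Theorem 5.** *Fix a graph $H$ with at least one edge, and let $1\le d\le n$. Put $\kappa=1$ if $H$ is complete multipartite, and $\kappa=2$ otherwise.*

*(a) Every $H$-separated $F\subseteq V(H)^n$ of $H$-dimension at most $d$ satisfies $\log|F|=O_H(d\log^\kappa(2n/d))$.*

*(b) Some such family satisfies $\log|F|=\Omega(d\log^\kappa(2n/d))$.*

In the conclusion we turn to conflicts on a set of positive measure. For total concepts of VC dimension $d$ that pairwise disagree with probability at least $\varepsilon$, Haussler [9] proved the bound $(O(1/\varepsilon))^d$. Partial concepts need an additional logarithm.

**Theorem 6.** *Let $d\ge1$ and $0<\varepsilon\le1/4$. Consider classes of partial concepts of VC dimension at most $d$ on finite probability spaces, in which any two members conflict with probability at least $\varepsilon$. The largest size of such a class is $2^{\Theta(d\log^2(1/\varepsilon))}$.*

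### 1.2 Comparison to previous work

The closest results are the lower bound for disambiguations in [3] and its use by Aiyer, Mansour, Moran, Shao, and Waknine [1]. The latter authors study sup-norm coverings of classes with bounded fat-shattering dimension. They prove an entropy bound $O(\log^2 n)$ at the optimal radius, and use [3] to show that the exponent 2 cannot be lowered there. They also prove the bound $O(\log n)$ when the radius is a constant factor larger. Alon, Hanneke, Moran, and Waknine [4] prove a covering analogue of Haussler's lemma for partial concepts.

These lower bounds for coverings do not give separated families. Consider the graph in which two concepts are adjacent if they conflict. The smallest size of a disambiguation is its chromatic number, while the largest size of a separated subclass is its clique number. The classes of [3] come from partitions of the edges of a graph into $n$ bicliques. A separated subclass then gives such a partition of a complete graph, so it has at most $n+1$ members by the Graham–Pollak theorem [8]. Our construction uses nothing about the Alon–Saks–Seymour problem.

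The upper bounds combine known ideas. Counting shattered sets is due to Pajor [12], the halving argument of Section 2 is from [3], and the tail estimate of Section 4 follows the approach of Rudelson and Vershynin [14]. The fingerprints of Section 3 form a code in the metric of Niederreiter [11] and Rosenbloom and Tsfasman [13]. We prove these ingredients in the form we need.

### 1.3 Notation

Logarithms are in base 2, and $[n]=\{1,\dots,n\}$. For a class $C$ of partial concepts, $\mathrm{sh}(C)$ is the number of sets that it shatters. Thus $\mathrm{sh}(\emptyset)=0$, and $\mathrm{sh}(C)\ge1$ if $C\neq\emptyset$. We write $C_{x=a}=\{c\in C: c(x)=a\}$.

Let $B(m,k)=\sum_{i\le k}\binom mi$. For integers $m\ge d\ge1$ and $k\ge d$ we have
$$B(m,k)\le(em/d)^k.\tag{1}$$
For $k\le m$ this follows from the standard estimate $B(m,k)\le(em/k)^k$. For $k>m$ it follows from $B(m,k)=2^m\le2^k$.

## 2 Upper bound for partial concepts

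We begin with a property of shattered sets that is also used in Section 4.

**Lemma 7.** *For every class $C$ and point $x$, we have $\mathrm{sh}(C)\ge\mathrm{sh}(C_{x=0})+\mathrm{sh}(C_{x=1})$.*

*Proof.* A set shattered by one of the two subclasses avoids $x$ and is shattered by $C$. If $S$ is shattered by both, then $C$ also shatters $S\cup\{x\}$. ∎

**Lemma 8 (cf. [3]).** *Let $1\le d\le n$. A class $C$ of VC dimension at most $d$ on at most $n$ points has a disambiguation of size at most $2^{d\log^2(en/d)}$.*

*Proof.* Fix an order of the points. Given $c\in C$, we build an extension of $c$ while maintaining a subclass $C'$ that contains $c$. Initially $C'=C$.

At a point $x$, choose $a\in\{0,1\}$ maximizing $\mathrm{sh}(C'_{x=a})$, with $a=0$ in case of a tie. If $c(x)\in\{a,\star\}$, output $a$. Otherwise output $1-a$, mark $x$, and replace $C'$ with $C'_{x=1-a}$.

By Lemma 7, each marking at least halves $\mathrm{sh}(C')$. This number starts at most at $(em/d)^d$ with $m=n$, by (1), and it stays positive. So at most $k=\lfloor d\log(en/d)\rfloor$ points are marked, and $k\ge d$. The marked set determines the whole run, and hence the output. The number of outputs is therefore at most $B(n,k)\le(en/d)^k$. ∎

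*Proof of Theorem 2(a).* Conflicting concepts have no common extension. So a separated class is no larger than any of its disambiguations, and Lemma 8 applies. ∎

## 3 Lower bound for partial concepts

We first choose the fingerprints. We then construct a class of dimension one, and finally take products.

### 3.1 Fingerprints

Fix $k\ge1$ and let $V=\mathbb F_2^k$. Given maps $h_1,\dots,h_k\colon V\to\mathbb F_2^{4k}$, let $\ell_j(a,a')$ be the length of the longest common prefix of $h_j(a)$ and $h_j(a')$.

**Lemma 9.** *The maps $h_1,\dots,h_k$ can be chosen so that, for all distinct $a,a'\in V$,*
$$\sum_{j=1}^k\ell_j(a,a')<4k.$$

*Proof.* Choose the $h_j$ to be independent, uniformly random linear maps. Then $\ell_j(a,a')$ is the number of leading zeros of $h_j(a-a')$.

Fix $v\ne0$, and let $Z_j$ be the number of leading zeros of $h_j(v)$. The vectors $h_j(v)$ are independent and uniform, so $\Pr[Z_j\ge t]\le2^{-t}$ for every integer $t\ge1$. Hence
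$$\mathbb E\big[(3/2)^{Z_j}\big]=1+\sum_{t\ge1}\tfrac13(3/2)^t\Pr[Z_j\ge t]\le1+\tfrac13\sum_{t\ge1}(3/4)^t=2.$$
By Markov's inequality,
$$\Pr\Big[\sum_jZ_j\ge4k\Big]\le2^k(2/3)^{4k}=(32/81)^k.$$
There are fewer than $2^k$ nonzero vectors $v$. So the conclusion fails with probability less than $(64/81)^k<1$. ∎

From now on we fix such maps. In particular $\ell_j(a,a')+1\le4k$ whenever $a\ne a'$.

### 3.2 A separated class of dimension one

**Lemma 10.** *For every $k\ge1$ there is a separated class of $2^{k^2}$ partial concepts on at most $2^{8k}$ points whose VC dimension is at most 1.*

*Proof.* A *point* is a tuple $x=(i,a,a',y)$, where

- $i\in[k]$,
- $a,a'$ are distinct elements of $V$,
- $y=(y_j)_{j\in[k]\setminus\{i\}}$, and $y_j$ is a binary string of length $\ell_j(a,a')+1$.

By Lemma 9, the strings $y_j$ have total length at most $5k$. So the number of points is at most $k\cdot2^{2k}\cdot2^{5k}\le2^{8k}$.

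For each $s=(s_1,\dots,s_k)\in V^k$, define a concept $c_s$ by
$$c_s(i,a,a',y)=\begin{cases}0&\text{if }s_i=a\text{ and, for every }j\ne i,\ y_j\text{ is a prefix of }h_i(s_j),\\ 1&\text{if }s_i=a',\\ \star&\text{otherwise.}\end{cases}$$
The indices are crossed on purpose: the length of $y_j$ is determined by $h_j$, while its content is compared with a value of $h_i$.

**Claim 10.1.** *If $s\ne t$, then $c_s$ and $c_t$ conflict.*

*Proof of Claim.* Choose $i$ with $s_i\ne t_i$. For $j\ne i$, let $y_j$ be the prefix of $h_i(s_j)$ of length $\ell_j(s_i,t_i)+1$. At the point $(i,s_i,t_i,y)$, the concept $c_s$ takes the value 0 and $c_t$ takes the value 1. ∎

**Claim 10.2.** *No two points are shattered.*

*Proof of Claim.* Suppose that $x=(i,a,a',y)$ and $z=(j,u,u',y')$ are shattered. By symmetry we may assume that
$$\ell_j(a,a')\ge\ell_i(u,u').\tag{2}$$
There are $s,t\in V^k$ with
$$c_s(x)=c_t(x)=0,\qquad c_s(z)=0,\qquad c_t(z)=1.$$
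The values at $z$ give $s_j=u$ and $t_j=u'$. The values at $x$ give $s_i=t_i=a$. Since $u\neq u'$, it follows that $i\ne j$.

The values at $x$ now show that $y_j$ is a prefix of both $h_i(s_j)=h_i(u)$ and $h_i(t_j)=h_i(u')$. Therefore
$$\ell_i(u,u')\ge|y_j|=\ell_j(a,a')+1,$$
which contradicts (2). ∎

By Claim 10.1, the $2^{k^2}$ concepts are distinct and form a separated class. By Claim 10.2, its VC dimension is at most 1. ∎

### 3.3 All values of the parameters

**Corollary 11.** *For every $m\ge1$ there is a separated class of VC dimension at most 1 on $m$ points with at least $\max\{2,\,2^{\log^2(2m)/324}\}$ members.*

*Proof.* If $m<256$, take the two constant functions 0 and 1. Otherwise apply Lemma 10 with $k=\lfloor(\log m)/8\rfloor$, and add points at which every concept is undefined. We have $k\ge(\log m)/16\ge\log(2m)/18$. ∎

*Proof of Theorem 2(b).* Let $m=\lfloor n/d\rfloor$, and let $C$ be the class from Corollary 11. Take $d$ disjoint copies of its domain. The class $C^d$ consists of all concepts whose restriction to each copy belongs to $C$. They are undefined on the remaining $n-dm$ points.

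Distinct members of $C^d$ differ on some copy, and so they conflict there. A shattered set has at most one point in each copy, so the VC dimension is at most $d$. Finally, $2m\ge\max\{2,n/d\}\ge\sqrt{2n/d}$. Hence
$$\log|C^d|\ge d\log^2(2m)/324\ge d\log^2(2n/d)/1296.\qquad∎$$

## 4 Upper bounds for general ranges

### 4.1 Cuts and tails

We handle integer and real values together. Fix an integer $b\ge2$ and a real number $w\ge1$. A *cut* is a pair $(x,r)$ with $x\in[n]$ and $r\in\{0,\dots,b-1\}$. With $f\in[0,b]^n$ we associate the following partial concept on the $nb$ cuts:
$$c_f(x,r)=\begin{cases}0&\text{if }f(x)\le r,\\1&\text{if }f(x)\ge r+w,\\\star&\text{otherwise.}\end{cases}$$
A family $F\subseteq[0,b]^n$ is *cut-separated* if $c_f$ and $c_g$ conflict for all distinct $f,g\in F$. Such a family is finite. We write $\mathrm{sh}(F)$ for the number of sets shattered by its associated class.

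**Observation 12.** *The associated class of $F$ has VC dimension at most $\mathrm{fat}_w(F)$.*

*Proof.* If $r<r'$, no associated concept is 0 at $(x,r)$ and 1 at $(x,r')$. So the cuts in a shattered set have distinct coordinates. Their thresholds show that these coordinates are $w$-shattered. ∎

The next lemma finds a large subfamily in which the values at each coordinate lie mostly in a short interval.

**Lemma 13.** *Let $F$ be a nonempty cut-separated family, and let $j\ge0$ be an integer. There are a subfamily $G\subseteq F$ with $|G|\ge|F|/\mathrm{sh}(F)^2$ and intervals $I_1,\dots,I_n$ with the following properties.*

1. *Each $I_x$ contains $2j\lceil w\rceil+1$ integers.*
2. *For every $x$, a uniformly random $f\in G$ satisfies $\Pr[f(x)\notin I_x]\le2^{-j}$.*

*Proof.* Choose a nonempty $G\subseteq F$ maximizing $|G|/\mathrm{sh}(G)^2$. Then $|G|\ge|F|/\mathrm{sh}(F)^2$. Moreover, every $G'\subseteq G$ with $|G'|=\alpha|G|$ satisfies $\mathrm{sh}(G')\ge\sqrt\alpha\,\mathrm{sh}(G)$.

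Together with Lemma 7, this gives, for every coordinate $x$ and integer $r$,
$$\sqrt{\Pr[f(x)\le r]}+\sqrt{\Pr[f(x)\ge r+w]}\le1.\tag{3}$$
If $(x,r)$ is not a cut, then one of the two events is empty, and (3) still holds.

Fix $x$ and put $u=\lceil w\rceil$. Let $\mu$ be the least integer with $\Pr[f(x)\le\mu]\ge1/2$. Define
$$p_i=\Pr[f(x)>\mu+iu],\qquad q_i=\Pr[f(x)\le\mu-1-iu].$$
Both sequences are nonincreasing, and $p_0,q_0\le1/2$.

Apply (3) with $r=\mu+iu$. The first probability is $1-p_i$ and the second is at least $p_{i+1}$. So
$$\sqrt{p_{i+1}}\le1-\sqrt{1-p_i}\le p_i.$$
Next apply (3) with $r=\mu-1-(i+1)u$. The first probability is $q_{i+1}$ and the second is at least $1-q_i$. So $\sqrt{q_{i+1}}\le q_i$.

Thus each sequence at least halves at every step, and $p_j+q_j\le2^{-j}$. We take $I_x=(\mu-1-ju,\ \mu+ju]$. ∎

### 4.2 Integer and real values

**Proposition 14.** *Let $1\le d\le n$. If $F\subseteq[0,b]^n$ is nonempty and cut-separated and $\mathrm{fat}_w(F)\le d$, then*
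$$\log|F|=O\big(d\log b+d\log^2(2wn/d)\big).$$

*Proof.* Put $Y=(enb/d)^d$. By Observation 12 and (1), $\mathrm{sh}(F)\le Y$. Apply Lemma 13 with $j=\lceil\log(2n/d)\rceil$ to obtain $G$ and the intervals $I_x$.

Call $x$ *exceptional* for $f\in G$ if $f(x)\notin I_x$. The expected number of exceptional coordinates is at most $n2^{-j}\le d/2$. So at least half of the members of $G$ have at most $d$ of them.

Group these members by their set of exceptional coordinates and by the values $\lceil f(x)\rceil$ on that set. The number of groups is at most $B(n,d)(b+1)^d\le Y^2$. Hence some group $G'$ satisfies
$$|G'|\ge|F|/(2Y^4).$$

Let $f,g\in G'$ be distinct. After exchanging them if necessary, there is a cut $(x,r)$ with $f(x)\le r$ and $g(x)\ge r+w$. At an exceptional coordinate the two functions differ by less than $1\le w$, so $x$ is not exceptional. Thus $f(x),g(x)\in I_x$, and so $r\in I_x$.

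Therefore the associated class of $G'$ remains separated when restricted to the cuts $(x,r)$ with $r\in I_x$. There are at most $m=n(2j\lceil w\rceil+1)$ such cuts. Since $1\le j\le2n/d$ and $\lceil w\rceil\le2w$, we have $m/d\le12w(n/d)^2$. Theorem 2(a) now gives
$$\log|F|\le1+4d\log(enb/d)+d\log^2\big(12ew(n/d)^2\big),$$
as required. ∎

*Proof of Theorem 3(a).* Take $w=2$. If $g(x)\ge f(x)+2$, then $c_f$ and $c_g$ conflict at the cut $(x,f(x))$. So $F$ is cut-separated, and Proposition 14 applies. ∎

*Proof of Theorem 4(a).* Divide all values by $\eta=(\lambda-1)\gamma$, and put $b=\lceil1/\eta\rceil$ and $w=1/(\lambda-1)$. The rescaled family lies in $[0,b]^n$, is $(w+1)$-separated, and has $\mathrm{fat}_w\le d$.

If $g(x)\ge f(x)+w+1$, then $c_f$ and $c_g$ conflict at the cut $(x,\lceil f(x)\rceil)$. So Proposition 14 applies. It remains to note that $w$ depends only on $\lambda$, and that $\log b=O_\lambda(\log(1/\gamma))$. ∎

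### 4.3 Conflict graphs

*Proof of Theorem 5(a).* Let $H$ have $h$ edges, and orient each edge arbitrarily. With $f\in V(H)^n$ associate a partial concept on $[n]\times E(H)$. At $(x,(a,a'))$ it is 0 if $f(x)=a$, it is 1 if $f(x)=a'$, and it is undefined otherwise.

A defined value at such a point determines $f(x)$. So the points of a shattered set have distinct coordinates, and the VC dimension is at most the $H$-dimension. An $H$-separated family gives a separated class. By Theorem 2(a), every $H$-separated family of $H$-dimension at most $d$ on at most $n$ coordinates satisfies
$$\log|F|\le d\log^2(ehn/d).\tag{4}$$
This proves the case $\kappa=2$.

Now let $H$ be complete multipartite with parts $P_1,\dots,P_q$. Encode $f$ by the total concept on $[n]\times[q]$ that is 1 at $(x,i)$ exactly when $f(x)\in P_i$. The encoding is injective on $F$.

Suppose that the encoded class shatters $m\ge d$ points, and choose $2^m$ members of $F$ that realize all patterns on them. Any two of these take values in different parts at one of the at most $m$ coordinates involved. So their restrictions to these coordinates are $H$-separated, and (4) gives $m\le d\log^2(ehm/d)$. Hence $m\le Kd$ for a positive integer $K$ depending only on $H$.

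The Sauer–Shelah lemma and (1) now give $|F|\le B(qn,Kd)\le(eqn/d)^{Kd}$. ∎

## 5 Lower bounds for general ranges

Throughout this section, $C$ is the class from Theorem 2(b). To match a sum of two terms up to a constant factor, it suffices to match each term with a separate family.

*Proof of Theorem 3(b).* In $C$, replace $0,\star,1$ with $0,1,2$, respectively. The resulting family is 2-separated. The only pair of its values at distance at least 2 is $\{0,2\}$, so every 2-shattered set is shattered by $C$. This gives the term $d\log^2(2n/d)$.

For the other term, take all functions that are even on the first $d$ coordinates and zero on the rest. This family is 2-separated and has $\mathrm{fat}_2\le d$. Its size is $(\lfloor b/2\rfloor+1)^d\ge b^{d/2}$. ∎

*Proof of Theorem 4(b).* In $C$, replace $0,\star,1$ with $0,\lambda\gamma/2,\lambda\gamma$. These values lie in $[0,1]$, and the family is $\lambda\gamma$-separated. Since $\lambda\gamma/2<\gamma$, the only pair of values at distance at least $\gamma$ is $\{0,\lambda\gamma\}$. So every $\gamma$-shattered set is shattered by $C$.

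For the other term, allow all multiples of $\lambda\gamma$ in $[0,1]$ on the first $d$ coordinates, and put zero on the rest. The number of these multiples is at least $\max\{2,1/(2\gamma)\}\ge\gamma^{-1/2}$. ∎

*Proof of Theorem 5(b).* Let $aa'$ be an edge of $H$. The words over $\{a,a'\}$ with at most $d$ letters $a'$ are $H$-separated and have $H$-dimension at most $d$. Their number is
$$B(n,d)\ge\max\{2^d,(n/d)^d\}\ge(2n/d)^{d/2}.$$
This proves the case $\kappa=1$.

If $H$ is not complete multipartite, then it has an edge $aa'$ and a third vertex $z$ adjacent to neither end. In $C$, replace $0,\star,1$ with $a,z,a'$. The only edge among these labels is $aa'$. So the family is $H$-separated, and its $H$-dimension equals the VC dimension of $C$. ∎

## 6 Conclusion

We finish with two consequences and some questions.

### 6.1 Conflicts of positive measure

*Proof of Theorem 6.* For the upper bound we use the sampling argument of Dudley [6]. Let the class have $N=2^{td}$ members. We may assume that $t\ge1$.

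Draw $m=\lceil2\ln N/\varepsilon\rceil$ independent points, and note that $d\le m\le3td/\varepsilon$. The probability that some pair of concepts has no conflict in the sample is at most $\binom N2e^{-\varepsilon m}<1$. So the restriction to some sample is a separated class of size $N$. Theorem 2(a) gives $t\le\log^2(9t/\varepsilon)$, and hence $t=O(\log^2(1/\varepsilon))$.

For the lower bound, put $m=\lfloor1/(4\varepsilon)\rfloor$. Let $C$ be the class from Corollary 11, and let $Q=|C|\ge2$. Since $2m\ge\max\{2,1/(4\varepsilon)\}\ge\varepsilon^{-1/3}$, we have $\log Q=\Omega(\log^2(1/\varepsilon))$.

Regard the members of $C^d$ as words of length $d$ over $C$. Choose a maximal set of words with pairwise Hamming distance at least $d/4$. By the entropy bound for binomial sums, a ball of radius $\lfloor d/4\rfloor$ has at most $2^{0.82d}(Q-1)^{d/4}$ elements. So the number of chosen words is at least
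$$\left(\frac{Q}{2^{0.82}(Q-1)^{1/4}}\right)^d\ge Q^{d/6}.$$
The last inequality is immediate for $Q=2$. For $Q\ge3$ it follows from $2^{0.82}\le Q^{0.52}$.

The chosen concepts have VC dimension at most $d$. Any two conflict on at least $d/4$ of the $dm$ points. Under the uniform distribution, this has probability at least $1/(4m)\ge\varepsilon$. ∎

### 6.2 Coverings

Take the disjoint union of the domains in Lemma 10 over all $k$, and leave each concept undefined outside its own domain. The resulting class still has VC dimension one. Now replace $0,\star,1$ with $0,\frac12,1$.

We obtain a single class with $\mathrm{fat}_\gamma\le1$ for every $\gamma>1/2$. For every $n$, it has $n^{\Omega(\log n)}$ members at pairwise distance 1 on some $n$ points. The restriction to the domain of one copy consists of these members and the constant $\frac12$. Any cover of the members themselves by balls of radius less than 1, centred at members, must use all of them.

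Theorem 2(b) also shows that Lemma 8 is tight up to the constant in the exponent. This gives an elementary proof that disambiguations can require quasi-polynomial size, a fact first established in [3].

### 6.3 Further research directions

Theorem 4 covers ratios $\lambda<2$. For sufficiently large ratios, the covering bound of [1] implies polynomial growth in $n$ for a fixed class. We do not know the ratio at which separated families change from quasi-polynomial to polynomial size, or whether intermediate growth rates occur.

For $d=1$, Theorem 2 determines the logarithm of the maximum size only up to a constant factor. It would be interesting to find the leading constant.

Finally, a class of VC dimension one consists of solutions to a constraint satisfaction instance over $\{0,1,\star\}$ in which every pair of variables has a forbidden pair of values from $\{0,1\}^2$. Such *full* instances were studied by Feder and Hell [10]. They showed that the corresponding list problems are NP-complete or solvable in quasi-polynomial time. By Lemma 10, covering all solutions by assignments of the lists $\{0,\star\}$ and $\{1,\star\}$ can require $n^{\Omega(\log n)}$ assignments. This limits algorithms that branch on lists, but it does not decide whether the quasi-polynomial cases are all polynomial.

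## References

[1] S. Aiyer, Y. Mansour, S. Moran, H. Shao, T. Waknine. Scale-sensitive shattering: learnability and evaluability at optimal scale. arXiv:2605.13684, 2026.

[2] N. Alon, S. Ben-David, N. Cesa-Bianchi, D. Haussler. Scale-sensitive dimensions, uniform convergence, and learnability. *Journal of the ACM* 44 (1997).

[3] N. Alon, S. Hanneke, R. Holzman, S. Moran. A theory of PAC learnability of partial concept classes. *FOCS* 2021.

[4] N. Alon, S. Hanneke, S. Moran, T. Waknine. Uniform convergence at optimal rate and scale. arXiv:2610.24336, 2026.

[5] K. Balodis, S. Ben-David, M. Göös, S. Jain, R. Kothari. Unambiguous DNFs and Alon–Saks–Seymour. *FOCS* 2021.

[6] R. M. Dudley. Central limit theorems for empirical measures. *Annals of Probability* 6 (1978).

[7] M. Göös. Lower bounds for clique vs. independent set. *FOCS* 2015.

[8] R. L. Graham, H. O. Pollak. On the addressing problem for loop switching. *Bell System Technical Journal* 50 (1971).

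[9] D. Haussler. Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik–Chervonenkis dimension. *Journal of Combinatorial Theory, Series A* 69 (1995).

[10] T. Feder, P. Hell. Full constraint satisfaction problems. *SIAM Journal on Computing* 36 (2006).

[11] H. Niederreiter. Point sets and sequences with small discrepancy. *Monatshefte für Mathematik* 104 (1987).

[12] A. Pajor. *Sous-espaces $\ell_1^n$ des espaces de Banach*. Hermann, 1985.

[13] M. Yu. Rosenbloom, M. A. Tsfasman. Codes for the $m$-metric. *Problems of Information Transmission* 33 (1997).

[14] M. Rudelson, R. Vershynin. Combinatorics of random processes and sections of convex bodies. *Annals of Mathematics* 164 (2006).

[15] N. Sauer. On the density of families of sets. *Journal of Combinatorial Theory, Series A* 13 (1972).

[16] S. Shelah. A combinatorial problem; stability and order for models and theories in infinitary languages. *Pacific Journal of Mathematics* 41 (1972).

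[17] V. N. Vapnik, A. Ya. Chervonenkis. On the uniform convergence of relative frequencies of events to their probabilities. *Theory of Probability and Its Applications* 16 (1971).
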